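\documentclass{amsart}
\usepackage{amsfonts,amsthm,amssymb,mathtools,array,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\e}{\varepsilon}
\newcommand{\Fil}{\mathfrak{F}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Tors}{\operatorname{Tors}}
\newcommand{\col}{\operatorname{col}}
\newcommand{\gldim}{\operatorname{gldim}}
\newcommand{\Kdim}{\operatorname{Kdim}}
\newcommand{\injdim}{\operatorname{injdim}}
\newcommand{\ls}[1]{(\!(#1)\!)}
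\newcommand{\ps}[1]{[\![#1]\!]}

\title{Local States of Modules and a Counterexample to Boyle's Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A ring is right QI if all its quasi-injective right modules are injective. Boyle conjectured in 1974 that such a ring is right hereditary. We disprove the conjecture: over any field and for every $n\geq 0$, we construct a simple domain of global dimension $n$ that is noetherian and QI on both sides. The method is to prescribe the category of torsion modules before constructing the ring.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{SecIntro}

Boyle studied in \cite{Boy74} the rings over which quasi-injectivity is the same as injectivity, the \emph{QI rings}. The following statement is known as Boyle's conjecture:
\begin{quote}
Every right QI ring is right hereditary.
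\end{quote}
Here a module $M$ is \emph{quasi-injective} if every homomorphism from a submodule of $M$ to $M$ extends to $M$. A ring is \emph{right hereditary} if its right global dimension is at most $1$. See \cite{Fai76} and \cite{JST12} for the history of the problem.

A right QI ring is right noetherian, and it is a right \emph{V-ring}: its simple right modules are injective (see \cite{Byr72,Boy74}). Conversely, Boyle shows that hereditary V-rings that are noetherian on both sides are QI. This covers the rings of differential polynomials of Cozzens \cite{Coz70}. The conjecture holds in Krull dimension at most $1$, by Michler and Villamayor \cite{MV73}. Faith \cite{Fai76} proves it under the \emph{restricted socle condition}, which asks that $R/I$ have a nonzero socle for each proper essential right ideal $I$. In the other direction, Cozzens and Johnson \cite{CJ72} give noetherian V-domains of higher global dimension. To our knowledge, however, no QI ring of global dimension greater than $1$ has been found.

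\medskip
We show that the conjecture is false, even if the QI condition is imposed on both sides. In the statement, $\Xi_R$ is the lattice of right (or left) ideals of $R$. Filters and their stability are defined in section \ref{SecStates}.

\begin{theorem*}[\ref{MainTheorem}]
Let $k$ be a field and $n\geq 0$. There is a $k$-algebra $R_n$ with the following properties, both on the left and on the right.
\begin{enumerate}
\item $R_n$ is a simple noetherian domain.
\item $\Xi_{R_n}$ has exactly $n+2$ filters. They form a chain, and all are stable.
\item $R_n$ is QI.
\item The global dimension and the Krull dimension of $R_n$ are equal to $n$.
\end{enumerate}
\end{theorem*}

Our terminology comes from Hora's \emph{local state classifier} \cite{Hor24}. In a Grothendieck topos, the colimit $\Xi$ of all monomorphisms records what can be seen of an element inside every subobject containing it. Hora proves that the internal filters of this single object classify all hyperconnected quotients. For modules, the local state of an element is its annihilator, and the matching classification is older: it is Gabriel's correspondence \cite{Gab62}. Table \ref{TableAnalogy} compares the two settings.

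\begin{table}[ht]
\centering
\begin{tabular}{m{2.7cm}|m{4cm}|m{4.3cm}}
 & actions of a monoid & modules over a ring\\ \hline
local state of $x$ & $\{(r,s)\mid xr=xs\}$ & $\{r\mid xr=0\}$\\ \hline
classifier $\Xi$ & right congruences & right ideals\\ \hline
filters classify & hyperconnected quotients & hereditary pretorsion classes
\end{tabular}
\caption{Local states in the two settings}\label{TableAnalogy}
\end{table}

In \cite{Hor24}, the category is given, and $\Xi$ is computed in order to list its filters. The QI condition is a condition on all filters of $\Xi_R$, and our rings have very few filters. From a suitable noetherian ring $A$, we build a domain $R$ whose nonzero local states are described by the submodules of the free modules $A^m$. Passing from $A$ to $R$ adds exactly one filter and raises the global dimension by exactly one. Two such steps, starting from a skew field, give a counterexample.

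Several ingredients come from elsewhere. The model for the step from $A$ to $R$ is Kashiwara's equivalence for $D$-modules \cite[\S1.6]{HTT08}. Our ring of infinite matrices is a completed form of the operator ring in Tate's theory of residues \cite{Tat68}. Constructing a noetherian ring inside a prescribed completion is a method of commutative algebra, developed in particular by Heitmann \cite{Hei93}. Finally, we rely on Cohn's free fields \cite{Coh06}.

\subsection*{Overview}
Section \ref{SecPre} collects the known results that we use. Section \ref{SecStates} expresses the QI condition through local states and explains the plan. Section \ref{SecConstruction} constructs $R$ from $A$. Section \ref{SecMain} computes the local states of $R$ and proves the main theorem. Section \ref{SecExamples} describes the smallest counterexample, and section \ref{SecConclusion} lists some remaining questions. Appendix \ref{AppClosed} proves a standard lemma on complete rings in the form that we need.

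\section{Terminology and preliminaries}\label{SecPre}

Rings have an identity, and modules are right modules unless we say otherwise. We write $\Mod R$ for the category of $R$-modules and $E(M)$ for the injective hull of $M$. ``Complete'' includes ``separated''. Polynomial and power series variables are central.

\subsection{Injective modules and noetherian domains}\label{SubsecFacts}
We use the following classical facts.
\begin{itemize}
\item A module $M$ is quasi-injective if and only if every endomorphism of $E(M)$ maps $M$ into $M$ \cite{JW61}.
\item The right global dimension $\gldim R$ is the supremum of the projective dimensions of the cyclic modules \cite{Aus55}.
\item A right noetherian domain $R$ is a right Ore domain, and its skew field of fractions $K$ is the injective hull of $R$. The \emph{torsion} modules, in which every element has a nonzero annihilator, form a full subcategory $\Tors R$ closed under submodules, quotients and direct sums. It contains $K/R$. See \cite{Ste75,MR01}.
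\end{itemize}
The category $\Tors R$ is also closed under essential extensions. Indeed, a non-torsion element generates a copy of $R$, which meets every torsion submodule trivially.

We write $\injdim$ for injective dimension and $\Kdim$ for Krull dimension in the sense of \cite[Chapter 6]{MR01}.

\subsection{Free fields}
Let $k\langle Z\rangle$ be the free algebra on a set $Z$. An $r\times r$ matrix over it is \emph{full} if it is not the product of an $r\times(r-1)$ matrix and an $(r-1)\times r$ matrix.

\begin{theorem}[Cohn {\cite[\S7.5]{Coh06}}]\label{ThmCohn}
The universal localization $F$ of $k\langle Z\rangle$ at all full matrices is a skew field containing $k\langle Z\rangle$, called the \emph{free field} on $Z$. Thus a homomorphism $k\langle Z\rangle\to C$ that makes every full matrix invertible extends uniquely to $F$.
\end{theorem}

For the rest of the paper, we fix a field $k$ and an infinite cardinal $\lambda\geq |k|$ with $\lambda^{\aleph_0}=\lambda$. We also fix a set $Z$ of cardinality $\lambda$ and the free field $F$ on $Z$. Then $|F|=\lambda$.

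\section{Local states of modules}\label{SecStates}

\subsection{Definition and intuition}
The local state classifier of the topos of right actions of a monoid is the set of its right congruences \cite{Hor24}; see also \cite{Rog23}. An $R$-module is an action of the multiplicative monoid of $R$, and the congruence attached to an element $x$ is congruence modulo the annihilator of $x$. This leads to the following definition.

\begin{definition}[Local states and filters]
Let $\Xi_R$ be the set of right ideals of $R$, with the action $I\cdot r=\{s\mid rs\in I\}$. The \emph{local state} of an element $x$ of a module is
\[
\xi(x)=\{r\in R\mid xr=0\}\in\Xi_R .
\]
A \emph{filter} of $\Xi_R$ is a nonempty upward closed subset that is closed under finite intersections and under the action.
\end{definition}

Monomorphisms preserve local states. Moreover, $\xi(xr)=\xi(x)\cdot r$, and the local state of a tuple is the intersection of the local states of its components.

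For a filter $\Fil$, let $\T_\Fil$ be the class of modules all of whose elements have local states in $\Fil$. The map $\Fil\mapsto\T_\Fil$ is an order isomorphism from filters to \emph{hereditary pretorsion classes}, that is, classes closed under submodules, quotients and direct sums (\cite{Gab62}, \cite[VI.4]{Ste75}). We call $\Fil$ \emph{stable} if $\T_\Fil$ is closed under essential extensions.

\subsection{Filters and QI rings}
The next criterion is well known. We include the short proof.

\begin{proposition}[Filter criterion]\label{PropCriterion}
If every filter of $\Xi_R$ is stable, then $R$ is right QI.
\end{proposition}
\begin{proof}
Let $M$ be quasi-injective and put $E=E(M)$. The right ideals that contain $\xi(x)$ for some finite tuple $x$ of elements of $M$ form a filter $\Fil$. We have $M\in\T_\Fil$, so $E\in\T_\Fil$ by stability.

Take $y\in E$, and choose $x=(x_1,\dots,x_s)\in M^s$ with $\xi(x)\subset\xi(y)$. The homomorphism $xR\to E$ sending $x$ to $y$ extends to $E^s$. Hence $y=\sum_i f_i(x_i)$ for some endomorphisms $f_i$ of $E$. Each $f_i$ maps $M$ into $M$, so $y\in M$. Therefore $M=E$.
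\end{proof}

\begin{proposition}[Adding one filter]\label{PropOneMore}
Let $R$ be a right noetherian domain and let $A$ be a ring with $\Mod A\simeq\Tors R$. Then the poset of filters of $\Xi_R$ is obtained from that of $\Xi_A$ by adding a new greatest element. If all filters of $\Xi_A$ are stable, then so are all filters of $\Xi_R$.
\end{proposition}
\begin{proof}
The only filter containing the zero ideal is $\Xi_R$ itself, which is stable. The other filters correspond to the hereditary pretorsion classes contained in $\Tors R$. Submodules, quotients, direct sums and essential extensions of torsion modules are the same in $\Tors R$ as in $\Mod R$. So the equivalence matches these classes with the hereditary pretorsion classes of $\Mod A$, and it preserves stability.
\end{proof}

\subsection{The plan}
This subsection is only motivation. Let $A$ be an algebra of characteristic $0$, and consider the Weyl algebra $A[t][\partial]$. By Kashiwara's equivalence, its modules on which $t$ is locally nilpotent are equivalent to $A$-modules. This is close to the hypothesis of Proposition \ref{PropOneMore}, but the Weyl algebra has many other torsion modules.

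To remove them, we want \emph{every} nonzero element of $R$ to behave like a power of $t$. We therefore use a second parameter $\e$, and we require the $\e$-adic leading term of each element to be a power series in $t$ over a skew field. The ring must still contain enough operators to play the role of $\partial$. We hide these in the higher terms in $\e$. A free field makes this possible, since its generators can be perturbed arbitrarily.

\section{Construction of the ring}\label{SecConstruction}

\subsection{Admissible rings}
\begin{definition}[Admissible ring]
An \emph{admissible ring} is a $k$-algebra $O$ with a central non-zero-divisor $\e$ such that
\begin{enumerate}
\item[(A1)] $O$ is $\e$-adically complete,
\item[(A2)] $|O|\leq\lambda$, and $O$ contains a copy of $F$ as a $k$-subalgebra,
\item[(A3)] $O[1/\e]$ is left and right noetherian.
\end{enumerate}
\end{definition}

\begin{example}[The first admissible ring]\label{ExBase}
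The ring $F\ps{\e}$ is admissible, since $F\ls{\e}$ is a skew field and $\lambda^{\aleph_0}=\lambda$.
\end{example}

Throughout this section and the next, $O$ is an admissible ring and $A=O[1/\e]$. The subgroups $\e^nO$ define a complete metrizable topology on $A$. Since $\e$ is not a unit of $O$, we have $F\cap\e O=0$.

\subsection{A ring of infinite matrices}
\begin{definition}[The rings $B$ and $B^+$]
Let $B$ be the set of matrices $b=(b_{ij})_{i,j\in\Z}$ over $O$ such that, for all $m,n\geq 0$, the set
\[
\{(i,j)\mid i\leq m,\ j\geq -m,\ b_{ij}\notin\e^nO\}
\]
is finite. Let $B^+$ be the set of $b\in B$ with $b_{ij}=0$ whenever $i<0\leq j$.
\end{definition}

\begin{lemma}[Basic properties of $B$]\label{LemB}
\leavevmode
\begin{enumerate}
\item $B$ is a ring under matrix multiplication, and $|B|\leq\lambda$. The scalar matrix $\e$ is a central non-zero-divisor, and $B$ is $\e$-adically complete.
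\item $B^+$ is a closed subring, and $B^+\cap\e^nB=\e^nB^+$.
\item Sending $\sum_i f_it^i$ to $(f_{i-j})_{i,j}$ embeds $F\ls{t}$ in $B$. We have $F\ls{t}\cap\e B=0$ and $F\ps{t}\subset B^+$. If $f\in F\ls{t}$, $h\in B$ and $f+\e h\in B^+$, then $f\in F\ps{t}$ and $h\in B^+$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $b,c\in B$, fix $m,n$, and work modulo $\e^n$. We claim that $b_{ij}c_{jl}\neq0$ for only finitely many $(i,j,l)$ with $i\leq m$ and $l\geq -m$. For $j\geq0$, only finitely many $(i,j)$ have $b_{ij}\neq0$, and each of these $j$ allows only finitely many $l$. The case $j<0$ is symmetric. So the sums defining $bc$ converge, and $bc\in B$.

For associativity, fix $i,l$ and a third matrix $d\in B$. Modulo $\e^n$, we have $b_{ij}=0$ for $j\gg0$ and $d_{j'l}=0$ for $j'\ll0$. Hence the double sum $\sum_{j,j'}b_{ij}c_{jj'}d_{j'l}$ has only finitely many nonzero terms.

A matrix of $B$ lies in $\e^nB$ if and only if all its entries lie in $\e^nO$. Thus an $\e$-adic Cauchy sequence converges uniformly in the entries, and its limit lies in $B$. Finally, $|B|\leq\lambda^{\aleph_0}=\lambda$.

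(2) Let $b,c\in B^+$ and $i<0\leq l$. Then $b_{ij}=0$ for $j\geq0$, and $c_{jl}=0$ for $j<0$. So $bc\in B^+$. The rest is checked entrywise.

(3) If $f_r=0$ for $r\ll0$, then only finitely many $(i,j)$ with $i\leq m$ and $j\geq-m$ have $f_{i-j}\neq0$. Matrix multiplication agrees with multiplication of series. The remaining assertions follow entrywise from $F\cap\e O=0$.
\end{proof}

\subsection{A skew field of matrices}
\begin{proposition}[Perturbed free field]\label{PropField}
There is a skew subfield $Q\subset B[1/\e]$, containing $k$ and $\e$, with the following properties.
\begin{enumerate}
\item[(Q1)] Every nonzero element of $Q$ has the form $\e^m(f+\e h)$ with $m\in\Z$, $0\neq f\in F\ls{t}$ and $h\in B$.
\item[(Q2)] For all $d\geq0$ and $h,y\in B^+$, there are nonzero $z,z'\in F$ such that
\[
(t^d+\e h)z+\e y\in Q\qquad\text{and}\qquad z'(t^d+\e h)+\e y\in Q .
\]
\item[(Q3)] The ring $O'=Q\cap B^+$ satisfies \textup{(A1)} and \textup{(A2)}.
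\end{enumerate}
\end{proposition}
\begin{proof}
Choose $Z'\subset Z$ with $|Z'|=|Z\setminus Z'|=\lambda$. Since $|B|\leq\lambda$, there is a surjection
\[
Z\setminus Z'\to\N\times B^+\times B^+\times\{\mathrm{right},\mathrm{left}\}.
\]
For each $z\in Z$, define $x_z\in B^+$ and $d_z\geq0$ as follows. If $z\in Z'$, put $x_z=z$ and $d_z=0$. Otherwise put $d_z=d$ and
\[
x_z=\begin{cases}
(t^d+\e h)z+\e y&\text{if }z\mapsto(d,h,y,\mathrm{right}),\\
z(t^d+\e h)+\e y&\text{if }z\mapsto(d,h,y,\mathrm{left}).
\end{cases}
\]
In all cases, $x_z\equiv t^{d_z}z$ modulo $\e B$.

Let $P$ be a full matrix over $k\langle Z\rangle$. Let $P_1$ be the matrix over $F[t]$ obtained by the substitution $z\mapsto t^{d_z}z$. We claim that $P_1$ is invertible over the skew field of fractions $F(t)\subset F\ls{t}$. Otherwise, after clearing denominators, $P_1v=0$ for a nonzero column $v$ over $F[t]$. Dividing by a power of $t-1$, we may assume $v(1)\neq0$. Evaluation at $t=1$ then gives $Pv(1)=0$. This is impossible, because $P$ is invertible over $F$.

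The matrix obtained from $P$ by $z\mapsto x_z$ is congruent to $P_1$ modulo $\e$. It is therefore invertible over the complete ring $B$. By Theorem \ref{ThmCohn}, we obtain $k$-algebra homomorphisms
\[
\sigma\colon F\to F\ls{t},\quad z\mapsto t^{d_z}z,\qquad\qquad
\tau\colon F\to B,\quad z\mapsto x_z .
\]
By the uniqueness in that theorem, $\sigma$ and $\tau$ agree modulo $\e B$.

Since $\e$ is central and $B$ is complete, $\tau$ extends to a ring homomorphism
\[
\hat\tau\colon F\ls{\e}\to B[1/\e],\qquad \sum_n f_n\e^n\mapsto\sum_n\tau(f_n)\e^n .
\]
Its image $Q$ is a skew field. If $f_m$ is the first nonzero coefficient of a series, then the image of that series is $\e^m(\sigma(f_m)+\e h)$ with $h\in B$, and $\sigma(f_m)\neq0$. This proves (Q1). Property (Q2) holds because $Q$ contains every $x_z$.

The same calculation and Lemma \ref{LemB}(3) give $Q\cap\e^nB=\hat\tau(\e^nF\ps{\e})$. So $Q\cap B$ is closed in $B$. By Lemma \ref{LemB}(2), $O'$ is closed in $B$ and $O'\cap\e^nB=\e^nO'$. This proves (A1).

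Clearly $|O'|\leq\lambda$. The algebra $k\langle Z'\rangle$ is a retract of $k\langle Z\rangle$, so its full matrices remain full over $k\langle Z\rangle$. Hence a bijection $Z\to Z'$ extends to an embedding $\iota\colon F\to F$. The homomorphism $\tau\iota$ agrees on $Z$, and therefore on $F$, with $\iota$ followed by the inclusion of $F$ as scalar matrices. So $\tau\iota(F)\subset Q\cap B^+$, which proves (A2).
\end{proof}

\begin{definition}[The ring $R$]
Fix $Q$ as in Proposition \ref{PropField}, and put
\[
R=O'[1/\e]=Q\cap B^+[1/\e].
\]
It is a domain, being a subring of a skew field.
\end{definition}

\begin{remark}[Left-right symmetry]\label{RemSymmetry}
The reflection $(b_{ij})\mapsto(b_{-1-j,\,-1-i})$ is an anti-isomorphism from $B$ to the corresponding ring over $O^\op$. It preserves $B^+$, and it carries $F\ls{t}$ to $F^\op\ls{t}$, fixing $t$. It preserves (Q1) and exchanges the two halves of (Q2). Subsections \ref{SubsecStatesR} and \ref{SubsecTorsion} use only (A1), (Q1), (Q2), the fact that $F$ is a skew subfield of $O$, and the fact that $A$ is right noetherian. Their results therefore also hold for left modules.
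\end{remark}

\section{Counterexamples to Boyle's conjecture}\label{SecMain}

The proof has three steps. We first describe the local states of $R$ by means of one bimodule $N$. We then show that $R$ satisfies the hypothesis of Proposition \ref{PropOneMore}. Last, we iterate.

\subsection{Local states of the new ring}\label{SubsecStatesR}
Let $N$ be the left $A$-module of rows $\nu=(\nu_j)_{j\geq0}$ over $A$ with $\nu_j\to0$. Let $N^\circ$ consist of the rows with entries in $O$. Then $N^\circ$ is $\e$-adically complete, and $N=N^\circ[1/\e]$. The ring $B^+$ acts on $N^\circ$ on the right by
\[
(\nu b)_j=\sum_{i\geq0}\nu_ib_{ij}\qquad(j\geq0).
\]
This is an action because $b_{ij}=0$ for $i<0\leq j$. It makes $N$ an $(A,B^+[1/\e])$-bimodule, and in particular an $(A,R)$-bimodule. The element $t$ acts as the shift $(\nu t)_j=\nu_{j+1}$.

For $q\in B[1/\e]$ and $i<0$, put $\rho_i(q)=(q_{ij})_{j\geq0}\in N$. For $r\in B^+[1/\e]$ we have $\rho_i(qr)=\rho_i(q)r$. Thus the maps $\rho_i\colon Q\to N$ are $R$-linear, and
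\begin{equation}\label{EqRows}
R=\{q\in Q\mid \rho_i(q)=0\text{ for all }i<0\}.
\end{equation}

\begin{lemma}[Principal right ideals are local states]\label{LemPrincipal}
Let $0\neq a\in R$. Then $Na=N$, and $\{\nu\in N\mid\nu a=0\}$ is a free left $A$-module of finite rank. If $p=(p_1,\dots,p_d)\in N^d$ is a basis of it, then $\xi(p)=aR$.
\end{lemma}
\begin{proof}
Since $\e$ is a central unit of $R$, we may assume by (Q1) that $a=f+\e h$ with $0\neq f\in F\ls{t}$ and $h\in B$. Then $a\in B^+$. By Lemma \ref{LemB}(3), $h\in B^+$ and $f=t^du$, where $d\geq0$ and $u$ is a unit of $F\ps{t}$.

For $b\in B^+$, consider the $O$-linear map
\[
\Theta_b\colon N^\circ\to N^\circ\oplus O^d,\qquad\nu\mapsto(\nu b,\ \nu_0,\dots,\nu_{d-1}).
\]
The map $\Theta_f$ is bijective, because $t^d$ deletes the first $d$ entries and $u$ acts bijectively. Moreover, $\Theta_a=\Theta_f+\e\Psi$, where $\Psi(\nu)=(\nu h,0)$. Since $N^\circ$ is complete, $\Theta_a$ is bijective too. Inverting $\e$, we find that $a$ acts surjectively on $N$, with a kernel that is free of rank $d$.

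Clearly $aR\subset\xi(p)$. Conversely, let $r\in\xi(p)$, so that $r$ kills the whole kernel. For $i<0$ we have $\rho_i(a^{-1})a=\rho_i(1)=0$. Hence $\rho_i(a^{-1}r)=\rho_i(a^{-1})r=0$. By \eqref{EqRows}, $a^{-1}r\in R$.
\end{proof}

We regard an element $\varphi\in N^m$ as a matrix with $m$ rows. Its columns $\varphi_0,\varphi_1,\dots$ lie in the right $A$-module $A^m$ and tend to $0$. Let $\col(\varphi)\subset A^m$ be the submodule that they generate. For a submodule $M\subset A^m$, put
\[
M^\sharp=\{\varphi\in N^m\mid\col(\varphi)\subset M\}.
\]

\begin{lemma}[Lifting null sequences]\label{LemLift}
Let $M\subset A^m$ be generated by the columns of an $m\times s$ matrix $g$. Then $M^\sharp$ is an $R$-submodule of $N^m$, and $M^\sharp=gN^s$. Moreover, there is $c\geq0$ such that every $\psi\in M^\sharp$ with entries in $\e^{c+1}O$ lies in $\e g(N^\circ)^s$.
\end{lemma}
\begin{proof}
By Lemma \ref{LemClosed}, there is $c\geq0$ with $M\cap\e^cO^m\subset gO^s$. Multiplying by $\e^n$ gives $M\cap\e^{c+n}O^m\subset g\,\e^nO^s$ for every $n\in\Z$.

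Let $\psi\in M^\sharp$. For each nonzero column $\psi_j$, take the greatest $n_j$ with $\psi_j\in\e^{c+n_j}O^m$, and write $\psi_j=go_j$ with $o_j\in\e^{n_j}O^s$. For a zero column, put $o_j=0$. Then $o_j\to0$, so the $o_j$ are the columns of some $\nu\in N^s$ with $\psi=g\nu$. If the entries of $\psi$ lie in $\e^{c+1}O$, then all $n_j\geq1$, and $\nu\in\e(N^\circ)^s$.

The inclusion $gN^s\subset M^\sharp$ is clear. Finally, $gN^s$ is an $R$-submodule because $N$ is a bimodule.
\end{proof}

\begin{proposition}[Submodules of $N^m$]\label{PropLattice}
Every $\varphi\in N^m$ satisfies $\xi(\varphi)\neq0$ and $\varphi R=\col(\varphi)^\sharp$. The map $M\mapsto M^\sharp$ is an isomorphism from the lattice of $A$-submodules of $A^m$ to the lattice of $R$-submodules of $N^m$.
\end{proposition}
\begin{proof}
Since $A$ is right noetherian, $M=\col(\varphi)$ is generated by the first $s$ columns of $\varphi$ for some $s$. Let $g$ be the matrix of these columns, and take $c$ as in Lemma \ref{LemLift}. For $\nu\in(N^\circ)^s$, let $[\nu]\in B^+$ have the entries of $\nu$ in the positions $0\leq i<s$, $j\geq0$, and zero elsewhere. Then $\varphi[\nu]=g\nu$.

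Choose $d$ with $\varphi_j\in\e^{c+1}O^m$ for all $j\geq d$. The element $\varphi t^d$ lies in $M^\sharp$ and has entries in $\e^{c+1}O$. So $\varphi t^d=\e g\nu$ for some $\nu\in(N^\circ)^s$. With $h=-[\nu]$, we obtain
\[
\varphi(t^d+\e h)=0 .
\]
For any $y\in B^+$, property (Q2) provides an element $x=(t^d+\e h)z+\e y$ of $Q\cap B^+\subset R$, and
\[
\varphi x=\e\varphi y .
\]
For $y=0$, this gives $x\in\xi(\varphi)$, and $x\neq0$ since $x\equiv t^dz$ modulo $\e B$. For $y=[\nu']$, it gives $g\nu'\in\varphi R$ for every $\nu'\in(N^\circ)^s$. As $\e$ is a unit of $R$, we conclude that $M^\sharp=gN^s\subset\varphi R$. The reverse inclusion holds because $M^\sharp$ is an $R$-submodule containing $\varphi$.

Each $v\in M$ is a column of $(v,0,0,\dots)\in M^\sharp$. Hence $M\subset M'$ if and only if $M^\sharp\subset M'^\sharp$. It remains to prove surjectivity. Let $Y\subset N^m$ be an $R$-submodule, and put $M=\sum_{\varphi\in Y}\col(\varphi)$. Then $Y\subset M^\sharp$. Since $A$ is right noetherian, $M=\col(\varphi^1)+\dots+\col(\varphi^l)$ for some $\varphi^1,\dots,\varphi^l\in Y$. The formula $M^\sharp=gN^s$ shows that $\sharp$ preserves finite sums. Thus $M^\sharp=\varphi^1R+\dots+\varphi^lR\subset Y$.
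\end{proof}

Together, the two results describe all nonzero local states. Each nonzero right ideal contains some $\xi(p)$ with $p\in N^d$. The interval of $\Xi_R$ above $\xi(p)$ is the lattice of submodules of the $A$-module $\col(p)$.

\subsection{Torsion modules}\label{SubsecTorsion}
\begin{proposition}[Torsion modules of $R$]\label{PropEquivalence}
The ring $R$ is a simple right noetherian domain, and $\omega=-\otimes_AN$ is an equivalence $\Mod A\to\Tors R$.
\end{proposition}
\begin{proof}
By Proposition \ref{PropLattice}, each $N^m$ is a noetherian torsion module. By Lemma \ref{LemPrincipal}, $R/aR$ embeds in some $N^d$ whenever $a\neq0$. So $R$ is right noetherian. Also, the finitely generated torsion modules are exactly the subquotients of the modules $N^m$.

\emph{Exactness.} Let $M\subset A^m$ be generated by the columns of an $m\times s$ matrix $g$, and let $M'$ be the kernel of $g\colon A^s\to A^m$. By Lemma \ref{LemLift}, the image of $M'\otimes_AN$ in $N^s$ is $M'^\sharp$. Hence $M\otimes_AN=N^s/M'^\sharp$. Looking at columns, we see that $M'^\sharp$ is the kernel of $g\colon N^s\to N^m$. So $M\otimes_AN\to N^m$ is injective, with image $M^\sharp$. Therefore $N$ is a flat left $A$-module, and $\omega$ is exact.

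\emph{Finitely generated modules.} We have $\omega(A^m/M)=N^m/M^\sharp$. By Proposition \ref{PropLattice}, for every finitely generated $X$, the functor $\omega$ gives a bijection from the submodules of $X$ to those of $\omega X$. In particular, $\omega X=0$ only if $X=0$. So, on finitely generated modules, the exact functor $\omega$ is faithful and reflects isomorphisms. Every subquotient of $N^m$ is in its essential image.

Let $X,X'$ be finitely generated, and let $f\colon\omega X\to\omega X'$ be $R$-linear. The graph of $f$ is $\omega G$ for some submodule $G\subset X\oplus X'$. The projection $G\to X$ becomes an isomorphism under $\omega$, so it is an isomorphism. Thus $G$ is the graph of a homomorphism $f_0$, and $\omega f_0=f$. This proves that $\omega$ is an equivalence between finitely generated $A$-modules and finitely generated torsion $R$-modules.

\emph{All modules.} Every module is the directed union of its finitely generated submodules. Directed unions are preserved by $\omega$, and by $\operatorname{Hom}(X,-)$ for finitely generated $X$. Hence the equivalence extends to $\Mod A\simeq\Tors R$.

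\emph{Simplicity.} Let $I$ be a two-sided ideal containing some $a\neq0$. Then $R/I$ is torsion, so $R/I\cong X\otimes_AN$ for some $X$. The element $a$ kills this module. It also acts surjectively on it, because $Na=N$. So $I=R$.
\end{proof}

Let $K\subset Q$ be the skew field of fractions of $R$.

\begin{lemma}[The module $N$]\label{LemSummand}
There is a nonzero $a\in R$ with $N\cong R/aR$. The module $N$ is a direct summand of $K/R$.
\end{lemma}
\begin{proof}
By (Q2) with $d=1$ and $h=y=0$, the ring $R$ contains $a=tz$ for some nonzero $z\in F$. Put
\[
p=\rho_{-1}(a^{-1})=(z^{-1},0,0,\dots)\in N .
\]
This element is a basis of the kernel of $a$ on $N$, so $\xi(p)=aR$ by Lemma \ref{LemPrincipal}. Since $\col(p)=A$, we have $pR=N$ by Proposition \ref{PropLattice}. Therefore the composite
\[
R/aR\xrightarrow{\ r\mapsto a^{-1}r\ }K/R\xrightarrow{\ \rho_{-1}\ }N
\]
is an isomorphism.
\end{proof}

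\begin{proposition}[Dimensions]\label{PropDim}
Suppose that $\gldim A=\injdim A_A=\Kdim A_A=n$ with $n$ finite. Then $\gldim R=\injdim R_R=\Kdim R_R=n+1$.
\end{proposition}
\begin{proof}
By Lemma \ref{LemSummand}, $N$ has projective dimension at most $1$. A finitely generated $A$-module $X$ has a resolution of length at most $n$ by finitely generated projective modules. Applying $\omega$, we resolve $\omega X$ by direct summands of powers of $N$. So $\omega X$ has projective dimension at most $n+1$. Every cyclic $R$-module is either free or of this form. Hence $\gldim R\leq n+1$.

The category $\Tors R$ is closed under quotients and essential extensions. So the minimal injective resolution of $N=\omega A$ lies in $\Tors R$, and it corresponds to the minimal injective resolution of $A$. Thus $\injdim N=n$. By Lemma \ref{LemSummand}, $\injdim K/R\geq n$ and $K\neq R$. Since $K=E(R)$, it follows that $\injdim R_R\geq n+1$. Together with $\injdim R_R\leq\gldim R$, this gives the first two equalities.

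Every proper quotient of $R_R$ has the submodule lattice of a finitely generated $A$-module, so it has Krull dimension at most $n$. Hence $\Kdim R_R\leq n+1$. For $a$ as in Lemma \ref{LemSummand}, every factor of the chain $R\supset aR\supset a^2R\supset\cdots$ is isomorphic to $N$, which has Krull dimension $n$. Hence $\Kdim R_R\geq n+1$.
\end{proof}

\subsection{Main theorem}
\begin{theorem}[Main theorem]\label{MainTheorem}
Let $k$ be a field and $n\geq 0$. There is a $k$-algebra $R_n$ with the following properties, both on the left and on the right.
\begin{enumerate}
\item $R_n$ is a simple noetherian domain.
\item $\Xi_{R_n}$ has exactly $n+2$ filters. They form a chain, and all are stable.
\item $R_n$ is QI.
\item The global dimension and the Krull dimension of $R_n$ are equal to $n$.
\end{enumerate}
\end{theorem}
\begin{proof}
We construct admissible rings $O_n$ by induction, so that $R_n=O_n[1/\e]$ satisfies (1), (2) and (4) and has self-injective dimension $n$, on both sides. Property (3) then follows from Proposition \ref{PropCriterion}.

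Put $O_0=F\ps{\e}$, as in Example \ref{ExBase}. Then $R_0=F\ls{\e}$ is a skew field. It has exactly two filters, both stable, and all three dimensions are $0$.

Given $O_n$, apply Proposition \ref{PropField} to $O=O_n$, and put $O_{n+1}=O'$. By Proposition \ref{PropEquivalence} and Remark \ref{RemSymmetry}, $R_{n+1}$ is a simple domain that is noetherian on both sides. With (Q3), this shows that $O_{n+1}$ is admissible.

The same proposition gives $\Mod R_n\simeq\Tors R_{n+1}$. So Proposition \ref{PropOneMore} proves (2) for $R_{n+1}$ on the right. Proposition \ref{PropDim} shows that its three dimensions on the right are $n+1$. The left-hand statements follow in the same way, by Remark \ref{RemSymmetry}.
\end{proof}

\section{Examples and Applications}\label{SecExamples}

\subsection{The smallest counterexample}
\begin{corollary}[Boyle's conjecture is false]
For $n\geq2$, the ring $R_n$ is left and right QI, but it is neither left nor right hereditary.
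\end{corollary}

If $k$ is countable, we may take $\lambda=2^{\aleph_0}$, so these rings can be chosen with the cardinality of the continuum.

\begin{example}[Dimensions one and two]
The torsion modules of $R_1$ are equivalent to vector spaces over $R_0$. So $R_1$ is a hereditary V-domain with a unique simple module, like the ring of Cozzens.

The four filters of $R_2$ correspond to the classes
\[
\{0\}\ \subset\ \{\text{semisimple modules}\}\ \subset\ \Tors R_2\ \subset\ \Mod R_2 .
\]
The module $N\cong R_2/aR_2$ corresponds to the free module $R_1$ under $\Mod R_1\simeq\Tors R_2$. Hence $N$ is not injective, although it is a quotient of the injective module $K$. This shows directly that $R_2$ is not hereditary. Moreover, $N$ has zero socle, so $R_2$ fails the restricted socle condition, as Faith's theorem requires.
\end{example}

\subsection{Simple and injective modules}
\begin{corollary}[Number of injective modules]
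Up to isomorphism, $R_n$ has exactly one simple module and exactly $n+1$ indecomposable injective modules, on each side.
\end{corollary}
\begin{proof}
This is clear for $n=0$. For $n\geq1$, the domain $R_n$ is not a skew field, so its simple modules are torsion. An indecomposable injective module that is not torsion contains a copy of $R_n$, so it is isomorphic to $K$. A torsion module is injective if and only if it is injective in $\Tors R_n$, because its injective hull is torsion. Now use $\Tors R_n\simeq\Mod R_{n-1}$ and induction.
\end{proof}

\section{Conclusions and future works}\label{SecConclusion}

The QI condition places no finite bound on global dimension. Indeed, a ring with only $n+2$ filters, all stable, can have global dimension $n$. We close with three questions that this paper does not answer.

First, is there a QI ring of infinite global dimension? Our induction has no limit step.

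Second, does Boyle's conjecture hold for finitely generated algebras over a field? Our rings are built from an uncountable family of free generators, so the construction says nothing about this case.

Third, is the QI condition left-right symmetric? The two halves of (Q2) control the two sides separately, and it would be interesting to know what happens when only one of them is imposed.

\appendix
\section{Submodules over a complete noetherian ring}\label{AppClosed}

For commutative Banach algebras, the following lemma is classical \cite[\S3.7]{BGR84}. The same argument works without commutativity.

\begin{lemma}[Open mapping lemma]\label{LemClosed}
Let $O$ be $\e$-adically complete, where $\e$ is a central non-zero-divisor, and suppose that $A=O[1/\e]$ is right noetherian. Let $g$ be an $m\times s$ matrix over $A$, and put $M=gA^s$. Then $M$ is closed in $A^m$, and $M\cap\e^cO^m\subset gO^s$ for some $c\geq0$.
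\end{lemma}
\begin{proof}
Suppose first that $M$ is closed. It is then a complete metric space, and it is the union of the subgroups $\e^{-n}gO^s$. By Baire's theorem, the closure of one of them is open in $M$. Multiplication by $\e$ is a homeomorphism, so the closure of $gO^s$ contains $U=M\cap\e^cO^m$ for some $c\geq0$. Since $\e U$ is open in $M$, we have $U\subset gO^s+\e U$. Iterating, we can write any $u\in U$ as
\[
u=g(o_0+\e o_1+\dots+\e^{n-1}o_{n-1})+\e^nu_n\qquad(o_i\in O^s,\ u_n\in U).
\]
Passing to the limit gives $u=g\sum_i\e^io_i\in gO^s$.

It remains to prove that $M$ is closed. Its closure $\overline M$ is a submodule, so it is generated by the columns of some $m\times r$ matrix $h$. By the first part, $\e hO^r$ is a neighborhood of $0$ in $\overline M$. Hence each column of $h$ lies in $M+\e hO^r$. In other words, the columns of $h(1-\e w)$ lie in $M$ for some $r\times r$ matrix $w$ over $O$. Since $O$ is complete, $1-\e w$ is invertible. So the columns of $h$ lie in $M$, and $\overline M=M$.
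\end{proof}

\begin{thebibliography}{BGR84}

\bibitem[Aus55]{Aus55} M. Auslander, \emph{On the dimension of modules and algebras III. Global dimension}, Nagoya Math. J. 9 (1955), 67--77.

\bibitem[BGR84]{BGR84} S. Bosch, U. G\"untzer and R. Remmert, \emph{Non-Archimedean Analysis}, Springer, 1984.

\bibitem[Boy74]{Boy74} A. K. Boyle, \emph{Hereditary QI-rings}, Trans. Amer. Math. Soc. 192 (1974), 115--120.

\bibitem[Byr72]{Byr72} K. A. Byrd, \emph{Rings whose quasi-injective modules are injective}, Proc. Amer. Math. Soc. 33 (1972), 235--240.

\bibitem[Coh06]{Coh06} P. M. Cohn, \emph{Free Ideal Rings and Localization in General Rings}, Cambridge University Press, 2006.

\bibitem[Coz70]{Coz70} J. H. Cozzens, \emph{Homological properties of the ring of differential polynomials}, Bull. Amer. Math. Soc. 76 (1970), 75--79.

\bibitem[CJ72]{CJ72} J. Cozzens and J. Johnson, \emph{Some applications of differential algebra to ring theory}, Proc. Amer. Math. Soc. 31 (1972), 354--356.

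\bibitem[Fai76]{Fai76} C. Faith, \emph{On hereditary rings and Boyle's conjecture}, Arch. Math. 27 (1976), 113--119.

\bibitem[Gab62]{Gab62} P. Gabriel, \emph{Des cat\'egories ab\'eliennes}, Bull. Soc. Math. France 90 (1962), 323--448.

\bibitem[Hei93]{Hei93} R. C. Heitmann, \emph{Characterization of completions of unique factorization domains}, Trans. Amer. Math. Soc. 337 (1993), 379--387.

\bibitem[Hor24]{Hor24} R. Hora, \emph{Internal parameterization of hyperconnected quotients}, Theory Appl. Categ. 42 (2024).

\bibitem[HTT08]{HTT08} R. Hotta, K. Takeuchi and T. Tanisaki, \emph{$D$-Modules, Perverse Sheaves, and Representation Theory}, Birkh\"auser, 2008.

\bibitem[JST12]{JST12} S. K. Jain, A. K. Srivastava and A. A. Tuganbaev, \emph{Cyclic Modules and the Structure of Rings}, Oxford University Press, 2012.

\bibitem[JW61]{JW61} R. E. Johnson and E. T. Wong, \emph{Quasi-injective modules and irreducible rings}, J. London Math. Soc. 36 (1961), 260--268.

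\bibitem[MR01]{MR01} J. C. McConnell and J. C. Robson, \emph{Noncommutative Noetherian Rings}, revised edition, American Mathematical Society, 2001.

\bibitem[MV73]{MV73} G. O. Michler and O. E. Villamayor, \emph{On rings whose simple modules are injective}, J. Algebra 25 (1973), 185--201.

\bibitem[Rog23]{Rog23} M. Rogers, \emph{Toposes of topological monoid actions}, Compositionality 5 (2023), arXiv:2105.00772.

\bibitem[Ste75]{Ste75} B. Stenstr\"om, \emph{Rings of Quotients}, Springer, 1975.

\bibitem[Tat68]{Tat68} J. Tate, \emph{Residues of differentials on curves}, Ann. Sci. \'Ecole Norm. Sup. (4) 1 (1968), 149--159.

\end{thebibliography}
\end{document}
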